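\documentclass[a4paper,11pt]{article}
\usepackage{amsfonts,amssymb,amsthm,amsmath}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newtheorem{problem}[thm]{Problem}
\newtheorem{main}{Main Theorem}
\def\oc{\mathcal{O}}\def\jc{\mathcal{J}}\def\pc{\mathcal{P}}\def\cc{\mathcal{C}}
\def\cb{\mathbb{C}}\def\pb{\mathbb{P}}\def\kb{\mathbb{K}}\def\eb{\mathbb{E}}
\def\mf{\mathfrak{m}}\def\ev{\mathrm{ev}}

\title{\textbf{Linear Bounds in the Kobayashi Conjecture\\ and Hyperbolicity of Adjoint Linear Systems}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $L$ be a very ample line bundle on a projective manifold $X$ of dimension $n$. We prove that a Zariski general member of $|dL|$ is Kobayashi hyperbolic for $d\geq d(n)$, where $d(n)\leq 200n$ for all $n$ and $d(n)=2n+O(\sqrt n\log n)$. The line bundle need not be a multiple of $L$: the same conclusion holds for $|K_X+mL+A|$, with $A$ any nef line bundle and $m\geq d(n)+n+1$. The leading terms $2n$ and $3n$ of these bounds are optimal.
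\end{abstract}

\section{Introduction}

Kobayashi predicted that general hypersurfaces of large degree in $\pb^n$ are hyperbolic. Here and below, \emph{general} means outside a proper Zariski closed subset. Proofs were given by Siu \cite{Siu15} and by Brotbek \cite{Bro17}. Brotbek's Wronskian method applies to $|dL|$ for a very ample line bundle $L$ on any projective $n$-fold $X$. Deng \cite{Den16} made it effective, with the bound
$$d\geq n^{n+1}(n+1)^{n+2}(n^3+2n^2+2n-1)+n^3+3n^2+3n.$$
In $\pb^n$, B\'erczi and Kirwan \cite{BK24} reached $d\geq16(2n-3)^3(10n-11)$, using a reduction of Riedl and Yang \cite{RY22}; see \cite{Cad24} for another polynomial bound. Very recently, Guo, Hou and Xie showed that \emph{almost every} hypersurface of degree $d\geq 2n-2$ in $\pb^n$ is hyperbolic when $n$ is large \cite{GHX26a}. They leave open whether this holds on a Zariski open set. They also settled the case of general surfaces in $\pb^3$ \cite{GHX26b}.

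\begin{problem}\label{pb1}
Does a bound close to $2n$ hold for general members of $|dL|$, on every $X$?
\end{problem}

These theorems all concern multiples of a single line bundle. If the Picard number of $X$ is at least two, there are arbitrarily positive ample classes which are not divisible, and for these the theorems say nothing. Moraga and Yeong \cite{MY24} conjecture, in the spirit of Fujita, that very general members of $|K_X+(3n+1)L|$ are algebraically hyperbolic for every ample $L$. This suggests a second question.

\begin{problem}\label{pb2}
Is the general member of every sufficiently positive adjoint linear system Kobayashi hyperbolic, with a bound depending only on $n$?
\end{problem}

We answer both questions when $L$ is very ample. Line bundles are written additively. We call a line bundle $P$ \emph{linearly presented} if there is a subspace $E_0\subset H^0(X,P)$ such that $E_0\otimes\oc_X\to P$ is surjective and its kernel, twisted by $L$, is globally generated. Put
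$$
d(n):=\begin{cases}200\,n&\text{if } 2\leq n<4\cdot10^6,\\ \lceil 2n+150\sqrt n\,\log n\rceil&\text{if } n\geq4\cdot10^6.\end{cases}
$$
Note that $d(n)\leq200n$ for all $n$.

\begin{thm}\label{general}
Let $X$ be a complex projective manifold of dimension $n\geq2$, let $L$ be very ample and let $P$ be linearly presented. For $d\geq d(n)$, a general member of $|P+dL|$ is Kobayashi hyperbolic.
\end{thm}

The case $P=\oc_X$ answers Problem \ref{pb1}.

\begin{main}\label{main}
For $X$ and $L$ as above and $d\geq d(n)$, a general member of $|dL|$ is Kobayashi hyperbolic.
\end{main}

Adjoint bundles are also linearly presented, and this answers Problem \ref{pb2}.

\begin{main}\label{adjoint}
For $X$ and $L$ as above, every nef line bundle $A$ and every $m\geq d(n)+n+1$, a general member of $|K_X+mL+A|$ is Kobayashi hyperbolic.
\end{main}

Every hypersurface of degree at most $2n-3$ in $\pb^n$ contains a line. Hence the leading terms $2n$ and $3n$ cannot be lowered.

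The idea of the proof is as follows. Given an entire curve $f$ in $\{F=0\}$, choose generic forms $\lambda_1,\lambda_2$ of degree $j$ and generic sections $G_1,G_2$, and write $F=G_0+\lambda_1G_1+\lambda_2G_2$. Then $f$ lifts to the variety
$$G_0+u_1G_1+u_2G_2=0,$$
which is a bundle of affine lines over $X\setminus\{G_1=G_2=0\}$. In Section \ref{indep} we show that, for $j$ slightly larger than $n/2$, the jet of the lift is generic in the direction of the fibres. A single nonzero negatively twisted jet differential then gives a contradiction, so there is no base locus to control. Section \ref{siegel} constructs such a differential when $d$ is slightly larger than $n+2j$.

Several ingredients have earlier sources. Lemma \ref{cev} is the argument of Clemens, Ein and Voisin \cite{Cle86,Ein88,Voi96}. Trading variations of the equation for additional variables is in the spirit of \cite{RY22}. Moving spaces of linear forms on the space of equations are central in \cite{GHX26a}. Lemma \ref{modules} is an elementary variant of the growth theorems of Macaulay and Green. The harmonic series behind Section \ref{siegel} is the one found in Demailly's Morse inequalities \cite{Dem11}.

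\section{Independence of Jets along a Generic Entire Curve}\label{indep}

Fix $X,L,P,E_0$ as in Theorem \ref{general} and an integer $d\geq2n$. Put
$$M=P+dL,\quad V=H^0(X,M),\quad S={\rm Sym}\,H^0(X,L),\quad E_a=S_a\cdot E_0\subset H^0(X,P+aL).$$
We do not indicate extensions of scalars in the notation.

\begin{lem}\label{syz}
Let $x$ be a point of $X$ with values in a field, and let $\mf\subset S_1$ be the space of linear forms vanishing at $x$. For $a\geq0$, $\mf E_a$ is the hyperplane of elements of $E_{a+1}$ vanishing at $x$. Moreover, $P+aL$ is linearly presented by $E_a$.
\end{lem}
\begin{proof}
Take $x_0\in S_1\setminus\mf$. Modulo $\mf E_a$, an element of $E_{a+1}$ has the form $x_0^{a+1}G$ with $G\in E_0$. If it vanishes at $x$, so does $G$. By hypothesis, the kernel of $S_1\otimes E_0\to E_1$ then contains an element $x_0\otimes G-\sum\mu_i\otimes G_i$ with $\mu_i\in\mf$. Thus $x_0^{a+1}G\in\mf E_a$.

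Consequently, if $G\in E_a$ vanishes at $x$, there is a relation $x_0G=\sum\mu_iG_i$ with $\mu_i\in\mf$ and $G_i\in E_a$. It is a global section of the twisted kernel, with value $x_0\otimes G$ at $x$.
\end{proof}

\begin{lem}\label{cev}
For each $t$, the set of $F\in V$ vanishing on an integral curve of $L$-degree $\leq t$ and geometric genus $\leq1$ is not Zariski dense.
\end{lem}
\begin{proof}
These curves form a bounded family. If the set were dense, we would obtain a smooth family of their normalizations over a base \'etale over $V$. Let $g:C\to X$ be a member, lying over $F$. Put $\delta=\deg g^*L$, and let $\mathcal N$ be $g^*T_X/T_C$ modulo torsion. The family gives a map $V\otimes\oc_C\to\mathcal N$, whose composite with $dF:\mathcal N\to g^*M$ is minus the evaluation.

Let $\mathcal Q\subset\mathcal N$ be the image of $E_d\otimes\oc_C$, of rank $q\leq n-1$. It surjects onto $g^*M$. By Lemma \ref{syz}, the kernel of this surjection twisted by $g^*L$ is globally generated. Hence $\deg\mathcal Q\geq(d-q+1)\delta$. The preimage of $\mathcal Q$ in $g^*T_X$ has rank $q+1$, and its degree is at least $\deg\mathcal Q$ because $\deg T_C\geq0$. This degree is at most $(q+2)\delta$, since $\Omega_X^{q+1}\otimes L^{\otimes(q+2)}$ is globally generated. So $d\leq2q+1\leq2n-1$, a contradiction.
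\end{proof}

\emph{Until the end of Section \ref{kob} we assume, for a contradiction, that the $F\in V$ with non-hyperbolic zero locus are Zariski dense.}

Let $\Bbbk_0\subset\cb$ be a countable field of definition of our data. Fix bases over $\Bbbk_0$ of the spaces above, including $(x_a)$ for $S_1$ and $(y_b)$ for $E_0$. Enumerate the hypersurfaces of $V$ defined over $\Bbbk_0$. For each $\nu\geq1$ choose $F_\nu$ with non-hyperbolic zero locus, outside the first $\nu$ hypersurfaces and outside the set of Lemma \ref{cev} for $t=\nu$. By Brody's lemma \cite{Bro78}, there is a nonconstant $f_\nu:\cb\to\{F_\nu=0\}$ with bounded derivative.

Let $\kb$ be the ultrapower of the field of meromorphic functions on $\cb$, for a nonprincipal ultrafilter on the indices $\nu$. Differentiation induces a derivation $D$ of $\kb$. Its field of constants $\cc$ is the ultrapower of $\cb$, and is algebraically closed. Any finite set of differential polynomial equations and inequations that holds in $\kb$ holds for a set of indices belonging to the ultrafilter, and conversely.

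The two sequences define $F\in V(\cc)$ and $f\in X(\kb)$. The coordinates of $F$ are algebraically independent over $\Bbbk_0$, and $F(f)=0$. We may assume that $x_0,y_0$ do not vanish at $f$, and use them to trivialize $L$ and $P$. Every section $G$ then has a value $G(f)\in\kb$. Write $z=(z_a)$, where $z_a=x_a(f)$, and put
$$h(t):=\dim_\cc{\rm Span}_\cc\{\lambda(f):\lambda\in S_t\}.$$

\begin{lem}\label{hilb}
We have $h(t)\geq\binom{t+2}2$ and $h(mr)\geq\binom{m+1}2\big(h(r)-2\big)$ for all $t,m,r\geq1$.
\end{lem}
\begin{proof}
The Zariski closure of $f_\nu(\cb)$ either has dimension $\geq2$ or is a curve of degree $>\nu$. In both cases, its general projection to $\pb^2$ satisfies no equation of degree $\leq\nu$. This gives the first inequality.

Hence the Zariski closure of $f$ over $\cc$ has dimension $\geq2$. Its $r$-th Veronese image spans $\pb^{h(r)-1}$. A general hyperplane section of this image is integral and spans the hyperplane. Its Hilbert function in degree $i$ is at least $i(h(r)-2)+1$, by the inequality $\dim AB\geq\dim A+\dim B-1$ for nonzero subspaces of a domain over an algebraically closed field. This number is therefore a lower bound for $h(ir)-h((i-1)r)$. Sum over $1\leq i\leq m$.
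\end{proof}

\begin{lem}\label{modules}
Let $N=\bigoplus_{a\geq0}N_a$ be a graded $S$-module over a field of characteristic zero, generated by the finite-dimensional space $N_0$. Let $b,s\geq1$.
\begin{enumerate}
\item[\rm(i)] We have $\dim N_{b+s}\leq(\dim N_b)^{1+s/b}$.
\item[\rm(ii)] Suppose that $\dim N_b\leq s\leq b/2$ and $\mf N_b=N_{b+1}$ for a subspace $\mf\subset S_1$. Then for some $a\in[b,b+s]$, no nonzero element of $N_a$ is killed by $\mf$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) By passing to an initial module, we reduce to a direct sum of quotients of $S$ by monomial ideals. Since $\sum c_i^\theta\leq(\sum c_i)^\theta$ for $\theta\geq1$, it suffices to treat one summand. Write its nonzero monomials as ordered words. Deleting a letter from such a word gives another. The Loomis--Whitney inequality states that $|A|^a\leq\prod_i|{\rm pr}_iA|$ for a finite set $A$ of words of length $a+1$, where ${\rm pr}_i$ deletes the $i$-th letter. It gives $(\dim N_{a+1})^a\leq(\dim N_a)^{a+1}$, and we iterate.

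(ii) We first show that $\ell^2N_{b-2}=N_b$ for some $\ell\in S_1$. Otherwise, for every $\ell$ there is a nonzero $\psi_\ell\in N_b^*$ killing $\ell^2N_{b-2}$. Squares span $S_2$, so a nonzero linear form on $N_a$, $a\geq2$, stays nonzero after composition with a general square. As $b\geq2s$, we can thus choose $\ell_0,\dots,\ell_s$ successively so that
$$\psi_{\ell_i}\circ(\ell_{i+1}^2\cdots\ell_s^2)\neq0\qquad(0\leq i\leq s).$$
The same product kills $\psi_{\ell_{i+1}},\dots,\psi_{\ell_s}$. So these $s+1$ forms are linearly independent, a contradiction.

For this $\ell$ we have $\ell^2N_{a-2}=N_a$ for all $a\geq b$. The maps $\ell:N_a\to N_{a+1}$ are thus surjective for $a\geq b$, and one of them is bijective with $a\leq b+s$. The operators $\ell^{-1}\mu$, $\mu\in\mf$, on this $N_a$ commute, since $(\ell^{-1}\mu)(\ell^{-1}\mu')\ell^2v=\mu\mu'v$. Their images span $N_a$, since $\mf N_a=N_{a+1}$. So the direct summand of $N_a$ on which they are all nilpotent is zero.
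\end{proof}

Let $\kappa\subset\cc$ be a finitely generated extension of $\Bbbk_0$. Let $\beta,p$ be integers with
$${\rm trdeg}_{\Bbbk_0}\kappa\leq\beta,\qquad{\rm trdeg}_\kappa\,\kappa(z)\leq p.$$
Put $K_i=\kappa(z,Dz,\dots,D^iz)$, so that ${\rm trdeg}_{\Bbbk_0}K_i\leq\beta+p(i+1)$. Let $K$ be generated by all the $K_i$ and the coordinates of $F$.

\begin{thm}\label{free}
Let $k,s,j$ be positive integers such that $s<j$, $p\leq2s\leq d-j$ and
\begin{equation}\label{star}
h(j-s)>k+\Big(\frac{s+1}{2s+1-p}\big(\beta+(p+1)(k+1)\big)\Big)^{1+\frac s{d-j}}.\tag{$\bigstar$}
\end{equation}
Let $G_1,G_2\in E_{d-j}(\cc)$ and $\lambda_1,\lambda_2\in S_j(\cc)$ have coordinates algebraically independent over $K$. Put $G_0=F-\lambda_1G_1-\lambda_2G_2$. Then the elements $D^i\big(\lambda_2(f)\big)$, $0\leq i\leq k$, are algebraically independent over the field generated by $K_k$ and the coordinates of $G_0,G_1,G_2$.
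\end{thm}

\begin{proof}
All spans are taken over the field $K'$ generated by $K$ and the coordinates of $G_1,G_2,\lambda_1,\lambda_2$. Derivations of $K'$ act on vectors coordinatewise.

The ring $S$ acts on $\bigoplus_tS_t^*$ by contraction. For $w\in V^*$ and $G\in E_{d-t}$, let $wG\in S_t^*$ be the form $\lambda\mapsto w(\lambda G)$. Let $\ev_t\in S_t^*$ be evaluation at $f$, and put
$$O_{t,i}={\rm Span}(\ev_t,D\ev_t,\dots,D^i\ev_t),\qquad O_{t,-1}=0.$$
By the Wronskian criterion, $\dim O_{t,i}=h(t)$ for large $i$. Let $\mf$ be the span of the $x_a-z_ax_0$. Leibniz's rule gives
\begin{equation}\label{contr}
x_0\cdot D^i\ev_t=D^i\ev_{t-1},\qquad\mf\cdot D^i\ev_t\subset O_{t-1,i-1}.
\end{equation}

Let $\Omega_i\subset\Omega_{K'/\Bbbk_0}$ be the span of ${\rm d}K_i$. As $F$ is generic, $w\mapsto w({\rm d}F)$ embeds $V^*$ in $\Omega_{K'/\Bbbk_0}$. Put
$$W_i=\{w\in V^*:w({\rm d}F)\in\Omega_i\}.$$
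This space is defined over $K$ and has dimension at most $\beta+p(i+1)$. The Lie derivative along $D$ kills ${\rm d}F$ and maps $\Omega_i$ to $\Omega_{i+1}$. Hence $DW_i\subset W_{i+1}$.

Suppose that the conclusion fails. Then there are $w\in V^*$ and $c_0,\dots,c_o\in K'$, with $o\leq k$ and $c_o\neq0$, such that
$$\sum_{i\leq o}c_i(D^i\ev_j)({\rm d}\lambda_2)+w({\rm d}F-G_1{\rm d}\lambda_1-G_2{\rm d}\lambda_2)\equiv0\pmod{\Omega_k,{\rm d}G_1,{\rm d}G_2}.$$
The coordinates of the ${\rm d}\lambda_e$ and ${\rm d}G_e$ are independent modulo ${\rm d}K$. Therefore
\begin{equation}\label{rel}
w\in W_k,\qquad wG_1=0,\qquad wG_2=\sum_{i\leq o}c_iD^i\ev_j.
\end{equation}
Put $w_i=D^iw$ and $T_{t,m}=\sum_{i\leq m}w_iE_{d-t}\subset S_t^*$.

\emph{Step 1: the spaces $T_{j,m}$ are small.} We have $w_i\in W_{k+i}$, $w_iG_1=0$ and $w_iG_2\in O_{j,k+i}$. Given $G_1',G_2'\in E_{d-j}$, take a $K$-derivation $\partial$ of $K'$ with $\partial G_e=G_e'$. It preserves $W_{k+i}$ and $O_{j,k+i}$. Applying it to these relations gives
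$$(w_iG_1',w_iG_2')\in\{(vG_1,vG_2):v\in W_{k+i}\}+(0\oplus O_{j,k+i}).$$
Hence $2\dim T_{j,m}\leq\beta+(p+1)(k+m+1)$ for all $m\geq0$.

From now on, let $m\geq1$ be minimal with $\dim T_{j,m}\leq\dim T_{j,m-1}+s$. Then $\dim T_{j,m-1}\geq(s+1)(m-1)$. Inserting this in the previous bound for $m-1$ gives
\begin{equation}\label{small}
\dim T_{j,m-1}\leq\frac{s+1}{2s+1-p}\big(\beta+(p+1)(k+1)\big).
\end{equation}

\emph{Step 2: they absorb all derivatives of the evaluation.} Put $\widetilde T_{t,i}=T_{t,i}+O_{t,o-1}$. For $t\leq j$, (\ref{contr}) and (\ref{rel}) show that $D^o\ev_t\in\widetilde T_{t,0}$. So
\begin{equation}\label{stable}
\ev_t\in\widetilde T_{t,m-1},\qquad D\widetilde T_{t,m-1}\subset\widetilde T_{t,m}\qquad(t\leq j).
\end{equation}
The spaces $N_a=\widetilde T_{d-a,m}/\widetilde T_{d-a,m-1}$, $0\leq a\leq d$, form a graded $S$-module. It is a quotient of $\bigoplus E_a$ under $G\mapsto w_mG$. For $b=d-j$ we have $\dim N_b\leq s$. Since $G_1$ maps to zero and $G_1(f)\neq0$, Lemma \ref{syz} gives $N_{b+1}=\mf N_b$. By Lemma \ref{modules}(ii), there is $t\in[j-s,j]$ such that no nonzero element of $N_{d-t}$ is killed by $\mf$.

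We claim that $O_{t,i}\subset\widetilde T_{t,m-1}$ for all $i$. For $i=0$ this is part of (\ref{stable}). If it holds for $i-1$, then $D^i\ev_t\in\widetilde T_{t,m}$ and
$$\mf\cdot D^i\ev_t\subset O_{t-1,i-1}=x_0\cdot O_{t,i-1}\subset\widetilde T_{t-1,m-1}.$$
So the class of $D^i\ev_t$ in $N_{d-t}$ is zero, which proves the claim.

Contracting with a power of $x_0$, we get $h(j-s)\leq k+\dim T_{j-s,m-1}$. Lemma \ref{modules}(i), applied to $\bigoplus_aT_{d-a,m-1}$, and (\ref{small}) now contradict (\ref{star}).
\end{proof}

\section{Effectivity of Jet Differentials on an Affine Bundle}\label{siegel}

Fix $k\geq1$ and $1\leq j\leq d$. Let $\Bbbk\supset\Bbbk_0$ be a field of constants with ${\rm trdeg}_\Bbbk\Bbbk(z)\leq p$. Let $G_0\in V$ and $G_1,G_2\in E_{d-j}$ be defined over $\Bbbk$, with $G_1(f)G_2(f)\neq0$. No genericity is assumed. In this section a section and its value at $f$ are denoted by the same letter, so that $x_0=y_0=1$.

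Let $u_1,u_2$ be differential indeterminates. Put $\eb^0=\Bbbk(z,\dots,D^kz)$ and
$$\Phi=G_0+u_1G_1+u_2G_2,\qquad\pc^0=\eb^0[D^iu_1,D^iu_2:i\leq k]/(\Phi,D\Phi,\dots,D^k\Phi).$$
Then $\pc^0$ is a polynomial ring over $\eb^0$ in the $D^iu_2$, and also in the $D^iu_1$.

A \emph{chart} is a set $U=\{x_ay_b\neq0\}\subset X$ containing $f$. Its coordinate ring $\oc(U)$ is generated by the $x_{a'}/x_a$ and $y_{b'}/y_b$. For $e=1,2$ put
$$\sigma_U=x_a^dy_b,\qquad G_{e,U}=G_e/(x_a^{d-j}y_b),\qquad u_{e,U}=u_e/x_a^j.$$
Note that $1/x_a$, $1/y_b$ and $1/\sigma_U$ come from $\oc(U)$. Let $\jc^0_U\subset\eb^0$ be the $\Bbbk$-algebra generated by the $D^i\varphi$, for $\varphi\in\oc(U)$ and $i\leq k$. The notation $[u_U]$ means that all $D^iu_{e,U}$ with $i\leq k$ are adjoined. Finally, put
$$\pi(c)=\prod_{i=1}^{k+1}\Big(1+\frac ci\Big)=\binom{k+1+c}c,\qquad\Lambda=(p+2)(k+1)+1.$$

\begin{thm}\label{exist}
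Suppose that, for some integer $\eta\geq1$,
\begin{equation}\label{loz}
\pi(d\eta)>{\rm e}\cdot\pi(j\eta)^2\,\big(d\eta\Lambda\,\pi(\eta)\big)^{p+1}.\tag{$\blacklozenge$}
\end{equation}
Then there are an integer $\ell<0$ and a nonzero $Q\in\pc^0$ such that $Q\in\sigma_U^\ell\,\jc^0_U[G_{e,U}^{-1}][u_U]$ for every chart $U$ and $e=1,2$.
\end{thm}

\begin{proof}
\emph{Step 1: a generic connection on $L$.} Let $\xi$ be another differential indeterminate. Put $\eb=\eb^0(\xi,\dots,D^{k-1}\xi)$ and $\pc=\pc^0\otimes\eb$. On a chart, put
$$\xi_U=\xi+Dx_a/x_a,\qquad\jc_U=\jc^0_U[\xi_U,\dots,D^{k-1}\xi_U].$$
It suffices to prove the theorem with $\pc,\jc_U$ in place of $\pc^0,\jc_U^0$. Indeed, $Q$ is then a polynomial in the $D^i\xi$. The coefficient of a monomial of maximal degree is unchanged by the translations $\xi\mapsto\xi_U$, so it has the required property.

Give weight $i$ to $D^i\varphi$ and $D^{i-1}\xi_U$, weight $i+1$ to $D^iu_{e,U}$, and weight $0$ to $G_{e,U}^{-1}$. A subscript $\leq m$ denotes the span of the monomials of weight at most $m$. Define $\Bbbk$-vector spaces
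\begin{align*}
A_{\ell,m}&=\textstyle\bigcap_{U,e}\sigma_U^\ell\,\jc_U[G_{e,U}^{-1}][u_U]_{\leq m}\ \subset\pc,\\
B_{\ell,m}&=\textstyle\bigcap_U\sigma_U^\ell\,\jc_U[u_U]_{\leq m}\ \subset\eb[D^iu_1,D^iu_2:i\leq k],\\
C_{\ell,m}&=\textstyle\bigcap_{U,e}\sigma_U^\ell\,\jc_U[G_{e,U}^{-1}]_{\leq m}\ \subset\eb.
\end{align*}
We must show that $A_{\ell,m}\neq0$ for some $\ell<0$.

\emph{Step 2: leading coefficients.} For $\alpha\in\mathbb N^{k+1}$ put $|\alpha|=\sum\alpha_i$ and $\|\alpha\|=\sum_{i=0}^k(i+1)\alpha_i$. We claim that
\begin{equation}\label{lead}
\dim B_{\ell,m}\leq\sum_\alpha\dim A_{\ell-|\alpha|,\,m-\|\alpha\|},\qquad
\dim A_{\ell,m}\leq\sum_\alpha\dim C_{\ell+m,\,m-\|\alpha\|}.
\end{equation}
Order monomials of equal degree lexicographically, with higher derivatives larger.

For a nonzero element of $B_{\ell,m}$, take its lowest-degree form along the ideal $(\Phi,\dots,D^k\Phi)$. Let $Q\prod(D^i\Phi)^{\alpha_i}$, with $Q\in\pc$, be the largest term of that form. After inverting $G_{e,U}$, we can replace the variables $D^iu_{e,U}$ by the $D^i(\Phi/\sigma_U)$, of weight $i+1$, without increasing weights. Moreover $D^i(\Phi/\sigma_U)$ equals $\sigma_U^{-1}D^i\Phi$ plus a combination of lower derivatives of $\Phi$. Hence $Q\in A_{\ell-|\alpha|,m-\|\alpha\|}$. Filtering by $\alpha$ gives the first inequality.

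Next write a nonzero element of $A_{\ell,m}$ as a polynomial in the $D^iu_2$. Let $c\prod(D^iu_2)^{\alpha_i}$ be its largest term of highest degree. In the variables $D^iu_1$, the corresponding term has the same exponent and has coefficient $c(-G_1/G_2)^{|\alpha|}$. Use the first expression when $G_{1,U}$ is inverted and the second when $G_{2,U}$ is inverted. In both cases we obtain
$$c\,G_1^{|\alpha|}\in\sigma_U^{\ell+|\alpha|}x_a^{-2j|\alpha|}\jc_U[G_{e,U}^{-1}]_{\leq m-\|\alpha\|}.$$
As $|\alpha|\leq m$, this element lies in $C_{\ell+m,m-\|\alpha\|}$. The second inequality follows.

\emph{Step 3: a finitely generated ring.} Put $x_a^{[i]}=(D+\xi)^ix_a$. Let $R=\bigoplus R_{\ell,m}\zeta^\ell\tau^m\subset\eb[\zeta,\tau]$ be the $\Bbbk$-algebra generated by $\tau$ and the elements
$$\zeta\,\tau^{i_1+\dots+i_d}\,y_b\,x_{a_1}^{[i_1]}\cdots x_{a_d}^{[i_d]}\qquad(0\leq i_1,\dots,i_d\leq k).$$
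On a chart we have $x_{a'}^{[i]}/x_a=(D+\xi_U)^i(x_{a'}/x_a)$. Since $L$ is very ample, the differentials of the $x_{a'}/x_a$ generate $\Omega^1_U$. It follows that $\jc_U$ is generated over $\Bbbk$ and $\oc(U)$, as a filtered algebra, by the elements $x_{a'}^{[i]}/x_a$ of weight $i$. In particular $R_{\ell,m}\subset\sigma_U^\ell(\jc_U)_{\leq m}$.

Let $\overline R$ be the normalization of $R$, and let $v$ be the valuation of one of its prime divisors. Call $U$ \emph{adapted} to $v$ if $v(x_a)$ and $v(y_b)$ are minimal. Then $v\geq0$ on $\oc(U)$. Until Step 5 we assume that
\begin{equation}\label{coprime}
\min\big(v(G_{1,U}),v(G_{2,U})\big)=0\quad\text{for all such $v$ and all $U$ adapted to $v$.}
\end{equation}
We have $v(\tau)\geq0$, $v(\zeta\sigma_U)\geq0$ and $v(\tau^ix_{a'}^{[i]}/x_a)\geq-v(\zeta\sigma_U)$. So (\ref{coprime}) gives
$$v(c\,\zeta^\ell\tau^m)\geq(\ell-m)\,v(\zeta\sigma_U)\qquad\text{for }c\in C_{\ell,m}.$$
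Hence $C_{\ell,m}\zeta^\ell\tau^m\subset\overline R$ if $\ell\geq m$. As $\overline R$ is a finite graded $R$-module, some nonzero homogeneous element, of bidegree $(\ell_0,m_0)$ say, multiplies it into $R$. Therefore
\begin{equation}\label{cond}
\dim C_{\ell,m}\leq\dim R_{\ell+\ell_0,m+m_0}\qquad(\ell\geq m).
\end{equation}

\emph{Step 4: counting.} Suppose that $A_{\ell,m}=0$ for all $\ell<0$. For $Y=A,B,R$ put
$$H_Y(\gamma,\gamma')=\sum_{\ell,m}\dim Y_{\ell,m}\,\exp\big(-\varepsilon(\gamma\ell+\gamma'm)\big).$$
We write $\lesssim$ for an inequality up to a factor tending to $1$ as $\varepsilon\to0^+$. The products below run over $1\leq i\leq k+1$.

The monomials in the $(D+j\xi)^iu_e$ are linearly independent over $\eb$. One of degree $q$ and weight $m$ lies in $B_{\lceil jq/d\rceil,m}$. Multiplying these monomials by elements of $R$, and then using (\ref{lead}), we get
$$H_R(d\eta,1)\prod\frac1{\varepsilon^2(i+j\eta)^2}\lesssim H_B(d\eta,1)\lesssim H_A(d\eta,1)\prod\frac1{\varepsilon(i+d\eta)}.$$
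Put $\gamma=1/(\Lambda+1)$. Only $\ell\geq0$ occurs in $H_A$, and $\gamma\ell+m=\gamma(\ell+m)+(1-\gamma)m$. So (\ref{lead}) and (\ref{cond}) give
$$H_A(d\eta,1)\leq H_A(\gamma,1)\lesssim H_R(\gamma,1-\gamma)\prod\frac1{\varepsilon(1-\gamma)i}.$$
In particular all these series converge, and
\begin{equation}\label{ratio}
\frac{\pi(d\eta)}{\pi(j\eta)^2}\lesssim\Big(1+\frac1\Lambda\Big)^{k+1}\frac{H_R(\gamma,1-\gamma)}{H_R(d\eta,1)}.
\end{equation}

To bound the last quotient, note that $R$ is finite over the algebra generated by $\tau$ and the elements $\zeta y_b(\tau^ix_a^{[i]})^d$. Such an element has bidegree $(1,di)$, and we call $i$ its order. Partitioning the standard monomials of a Gr\"obner basis gives a finite direct sum $R=\bigoplus_Ir_I\,\Bbbk[I]$ (a Stanley decomposition). Here $r_I$ is homogeneous and $I$ is an algebraically independent set of these generators.

The generators of order $\leq i$ are algebraic over the field generated over $\Bbbk$ by $\zeta$, the $\tau^{i'}D^{i'-1}\xi$ with $1\leq i'\leq i$, and the $\tau^{i'}D^{i'}z_c$ with $0\leq i'\leq i$, where $z_c$ runs through a transcendence basis of $\Bbbk(z)$. So each $I$ contains at most $(p+1)(i+1)$ of them.

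Compare the two series in (\ref{ratio}) summand by summand. As $\varepsilon\to0$, each element of $I$ contributes to the quotient a factor $1+1/\Lambda$ times
$$1\ \text{ for }\tau,\qquad d\eta\Lambda\ \text{ in order }0,\qquad\frac{di+d\eta}{di+1/\Lambda}\leq1+\frac\eta i\ \text{ in order }i\geq1.$$
These bounds are at least $1$ and decrease with the order. So their product is largest when there are $p+1$ generators of each order. Hence
$$\frac{\pi(d\eta)}{\pi(j\eta)^2}\leq\Big(1+\frac1\Lambda\Big)^\Lambda\big(d\eta\Lambda\,\pi(\eta)\big)^{p+1},$$
contrary to (\ref{loz}).

\emph{Step 5: removal of (\ref{coprime}).} Only finitely many $v$ satisfy $v(G_{1,U})>0$ on an adapted chart. Since $x_a^{d-j}y_b\in E_{d-j}$, a general $G\in E_{d-j}$ satisfies $v(G_U)=0$ for all of them. Adjoin a transcendental constant $\theta$. Over $\Bbbk(\theta)$, the relevant valuations are the Gauss extensions of these $v$. So the pair $(G_1,G_2+\theta G)$ satisfies (\ref{coprime}), and we obtain a nonzero $Q(\theta)$ with $\ell<0$ for this pair.

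After clearing denominators in $\Bbbk[\theta]$, each local expression of $Q(\theta)$ has as numerator a polynomial in $\theta$ and the $D^iu_{3-e,U}$, with coefficients in $\jc_U$. Over the discrete valuation ring $\eb[\theta]_{(\theta)}$, the deformation of $\pc$ is still a polynomial ring in the $D^iu_1$, and also in the $D^iu_2$. Therefore all numerators have the same order in $\theta$. Divide by that power of $\theta$ and set $\theta=0$. The result is a nonzero element of $\pc$ with the required local expressions.
\end{proof}

\section{Linear Bounds in the Kobayashi Conjecture}\label{kob}

We first combine the two preceding sections.

\begin{thm}\label{incompatible}
No choice of $\kappa,\beta,p,k,s,j,\eta$ satisfies both the numerical hypotheses of Theorem \ref{free} and Condition {\rm(\ref{loz})}.
\end{thm}
\begin{proof}
Fix smooth Hermitian metrics on our line bundles, with positive curvature on $M$. Represent the generators of $\kappa$ by sequences of complex numbers. For each $\nu$, choose complex points $G_{1,\nu},G_{2,\nu}\in E_{d-j}$ and $\lambda_{1,\nu},\lambda_{2,\nu}\in S_j$ with the following properties.
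\begin{enumerate}
\item[(1)] Their coordinates are algebraically independent over the countable differential field generated over $\Bbbk_0$ by $F_\nu$, $f_\nu$ and the $\nu$-th terms of these sequences.
\item[(2)] The curve $f_\nu$ misses $\{G_{1,\nu}=G_{2,\nu}=0\}$.
\item[(3)] $\displaystyle\liminf_{\rho\to\infty}\int_0^{2\pi}\log^+\big\|G_{1,\nu}\big(f_\nu(\rho {\rm e}^{i\vartheta})\big)\big\|^{-1}d\vartheta<\infty$.
\end{enumerate}
Almost every choice will do. Property (1) excludes countably many proper algebraic subsets. Property (2) holds because $E_{d-j}$ has no base point and $G_{1,\nu}\circ f_\nu$ has countably many zeros. For (3), the mean of $\log^+\|G(x)\|^{-1}$ over a ball of $E_{d-j}$ is bounded independently of $x\in X$, and we apply Fatou's lemma.

The resulting $G_e,\lambda_e$ over $\cc$ satisfy the hypothesis of Theorem \ref{free}. Apply Theorem \ref{exist} over the field $\Bbbk$ generated by $\kappa$ and the coordinates of $G_0,G_1,G_2$. Since $F(f)=0$, the substitution $u_e=\lambda_e(f)$ defines a homomorphism $\pc^0\to\kb$. By Theorem \ref{free} it is injective. So the image of $Q$ is nonzero.

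This nonvanishing and the finitely many local expressions of $Q$ hold simultaneously at some index $\nu$. We obtain a nonzero meromorphic section $q$ of $f_\nu^*(\ell M)$, with $\ell<0$. In the frame $\sigma_U^\ell$, and for each $e$, it is a polynomial with complex coefficients in $(G_{e,\nu,U}\circ f_\nu)^{-1}$ and the derivatives of finitely many $\varphi\circ f_\nu$, $\varphi\in\oc(U)$. By (2), $q$ is holomorphic.

At each point, use a chart for which $|x_a|$ and $|y_b|$ are maximal. As $f_\nu$ has bounded derivative, Cauchy's estimates bound all these derivatives uniformly. Thus, for some constant $c$,
$$\log\|q\|\leq c+c\log^+\|G_{1,\nu}\circ f_\nu\|^{-1}.$$
But $\log\|q\|$ is subharmonic and not harmonic, because $\ell<0$ and $f_\nu$ is nonconstant. Its circular means therefore tend to $+\infty$. This contradicts (3).
\end{proof}

\begin{lem}\label{num}
Let $d\geq400$ and $p+4\leq d$. Condition {\rm(\ref{loz})} holds for a suitable $\eta$ in each of the following cases:
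\begin{enumerate}
\item[\rm(a)] $(d-2j-p-2)\log(k+1)\geq3d\log d$;
\item[\rm(b)] $k+1=d$, $\ 6j\leq d$ and $(p+1)\log\big((p+3)d^3\big)\leq0.4\,d$.
\end{enumerate}
\end{lem}
\begin{proof}
(a) Take $\eta=d$. We have $c\log\frac{k+1}c\leq\log\pi(c)\leq c(1+\log(k+1))$ and $\Lambda\leq d(k+1)$. So the logarithm of the quotient of the two sides of (\ref{loz}), divided by $d$, is at least
$$(d-2j-p-2)\log(k+1)-2d\log d-d-3\log d>0.$$

(b) Take $\eta=1$. We have $\pi(d)\geq4^d/(2d+1)$ and $\pi(j)\leq7^j(7/6)^d$. Hence
$$\log\big(\pi(d)/\pi(j)^2\big)\geq0.429\,d-\log(2d+1)>0.4\,d+1.$$
On the other hand, $d\Lambda\pi(1)=d(d+1)\Lambda\leq(p+3)d^3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
By Lemma \ref{syz}, multiples of $L$ can be absorbed in $P$. So it suffices to treat one value $d\leq d(n)$ for each $n$. In each case we give parameters that contradict Theorem \ref{incompatible}.

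\medskip\noindent\emph{Dimensions $n\leq60000$.} Take
$$d=200n,\quad\kappa=\Bbbk_0,\quad\beta=0,\quad p=s=n,\quad j=33n,\quad k+1=d.$$
Here $\log((p+3)d^3)$ is less than $60$, and less than $20$ if $n=2$. So Lemma \ref{num}(b) applies. Moreover $(p+1)(k+1)\leq300n^2<{\rm e}^{28}$, $s/(d-j)=1/167$ and ${\rm e}^{28/167}<1.2$. The right side of (\ref{star}) is thus less than $200n+360n^2\leq460n^2$. By Lemma \ref{hilb}, the left side $h(32n)$ exceeds $512n^2$.

\medskip\noindent\emph{Dimensions $n>60000$.} Put
$$r=\max\big(200,\lceil\sqrt n/10\rceil\big),\qquad d=200r^2+\lceil3000\,r\log r\rceil.$$
Then $n\leq100r^2$, $d\leq300r^2$ and $\log d\leq3.1\log r$. Let us check that $d\leq d(n)$. If $n<4\cdot10^6$, then $r=200$ and $d<1.2\cdot10^7<200n$. Otherwise $r\leq\sqrt n/10+1\leq\sqrt n/9$, and
$$d\leq2n+40\sqrt n+201+(300\sqrt n+3000)\big(\tfrac12\log n-\log9\big)\leq2n+150\sqrt n\log n.$$

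\emph{Case 1: $h(r)\geq10^r$.} Take
$$\kappa=\Bbbk_0,\quad\beta=0,\quad p=100r^2,\quad s=p/2,\quad j=s+r,\quad k+1=3^r.$$
The right side of (\ref{star}) is at most $3^r+(p^23^r)^{3/2}<10^r$. Also
$$(d-2j-p-2)\log(k+1)\geq2900\,r^2\log r\geq3d\log d,$$
so Lemma \ref{num}(a) applies.

\emph{Case 2: $h:=h(r)<10^r$.} We enlarge $\kappa$ to make $p={\rm trdeg}_\kappa\kappa(z)$ small. Start with $\kappa=\Bbbk_0$. If $\binom{p+r}r>h$, choose a transcendence basis among the $z_a$ and $h+1$ monomials of degree $\leq r$ in it. These monomials satisfy a linear relation over $\cc$. Normalize one coefficient to $1$ and adjoin the other $h$ to $\kappa$. This lowers $p$. After at most $n$ steps we reach a field $\kappa$ with
$${\rm trdeg}_{\Bbbk_0}\kappa\leq\beta:=nh,\qquad\Big(1+\frac pr\Big)^r\leq\binom{p+r}r\leq h.$$
Thus $p+1\leq\min(9r,h)$. Also $p\geq2$ by Lemma \ref{hilb}. Take
$$s=p,\qquad j=32r^2+p\leq33r^2,\qquad k+1=d.$$
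Lemma \ref{num}(b) applies, because $(p+1)\log((p+3)d^3)\leq36r\log d\leq80r^2$. Next,
$$\beta+(p+1)(k+1)\leq400r^2h<11^r,\qquad\frac s{d-j}\leq\frac9{167r},\qquad11^{9/167}<1.14.$$
So the right side of (\ref{star}) is less than $300r^2+456r^2h$. By Lemma \ref{hilb}, the left side $h(32r^2)$ is at least $512r^2(h-2)$. This is larger, since $h\geq\binom{r+2}2$.

In all cases we have a contradiction. So the equations with non-hyperbolic zero locus are not Zariski dense in $V$. This proves Theorem \ref{general}, and with it Main Theorem \ref{main}.
\end{proof}

\section{Effectivity for Adjoint Linear Systems}

Recall that a coherent sheaf $\mathcal F$ on a projective space is \emph{$c$-regular} if $H^i(\mathcal F(c-i))=0$ for all $i>0$. In that case $\mathcal F(c)$ is globally generated \cite[Theorem 1.8.3]{Laz04}.

\begin{lem}\label{adj}
If $A$ is nef, then $P=K_X+(n+1)L+A$ is linearly presented.
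\end{lem}
\begin{proof}
Embed $X$ in a projective space $\pb$ by $|L|$. By Kodaira vanishing, $P$ is $0$-regular on $\pb$, hence globally generated. Let $\mathcal K$ be the kernel of $H^0(X,P)\otimes\oc_\pb\to P$. Then $H^1(\mathcal K)=0$. For $i\geq2$, the group $H^i(\mathcal K(1-i))$ vanishes because $H^{i-1}(P(1-i))$ and $H^i(\oc_\pb(1-i))$ do. So $\mathcal K(1)$ is globally generated. Finally, $\mathcal K|_X$ surjects onto the kernel of $H^0(X,P)\otimes\oc_X\to P$.
\end{proof}

Main Theorem \ref{adjoint} follows by applying Theorem \ref{general} to this $P$, with $d=m-n-1$. In particular, on every projective manifold of dimension at least two, all line bundles in a fixed translate of the nef cone have a hyperbolic general member.

\begin{rem}
\rm The exact thresholds suggested by $\pb^n$, for $n\geq4$, are $2n-2$ in Main Theorem \ref{main} and $3n-1$ in Main Theorem \ref{adjoint}. We reach them only up to $O(\sqrt n\log n)$. We also use the very ampleness of $L$, so the conjecture of \cite{MY24} for an arbitrary ample $L$ is not settled here.
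\end{rem}

\end{document}
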